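\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\title{Hyperfiniteness of linear representations\\ without the Atiyah condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Elek proved that a convergent sequence of linear representations over a finite field is hyperfinite exactly when its limit is amenable, provided that all limiting ranks are integers. We remove the integrality hypothesis and allow an arbitrary base field. We also prove a finite version, with constants independent of the field, which settles a conjecture of Elek on modules over finite dimensional algebras. As an application, we show that two matrices that almost commute in the rank metric are close to commuting matrices.
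\end{abstract}

\tableofcontents

\section{Introduction}

\noindent{\bf Graph limits.}
A sequence of bounded degree graphs is hyperfinite if deleting an arbitrarily small proportion of the edges breaks the graphs into pieces of bounded size. Three theorems describe how this property interacts with local convergence. Schramm \cite{Schramm} showed that it can be read off from the limit. By the work of Connes, Feldman and Weiss \cite{CFW}, the relevant property of the limit is a F\o lner condition. Newman and Sohler \cite{NS} (see also \cite{E12}) showed that a hyperfinite graph is determined, up to a small proportion of its edges, by its size and local statistics. We prove linear counterparts of all three.

\vskip 0.15in
\noindent{\bf Linear representations.}
In Elek's theory \cite{E14}, graphs are replaced by finite dimensional representations of a free group over a finite field, and local statistics by ranks of matrices over the group algebra. The limit is a representation in a continuous algebra. If all limiting ranks are integers (the \emph{Atiyah condition}), this algebra can be taken to be a skew field generated by the representation. The main theorem of \cite{E14} says that, in this case, the sequence is hyperfinite if and only if the skew field is amenable.

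The Atiyah condition is restrictive. For instance, it fails for the regular representation of every nontrivial finite group. In \cite{E15}, Elek studied limits in matrix algebras over amenable skew fields. He also conjectured a Newman--Sohler theorem for modules over finite dimensional algebras, and proved it for string algebras. Recently Bachner \cite{Bachner} proved, over any field, that the linear sofic representations of a finitely generated amenable domain are unique up to conjugacy. The tilings in \cite{E14} and \cite{Bachner} are built greedily, using the fact that every nonzero element has almost full rank. We replace this step by a Hall type condition that makes sense for arbitrary ranks.

\vskip 0.15in
\noindent{\bf Almost commuting matrices.}
Elek and Grabowski \cite{EG} proved that unitary or self-adjoint matrices with commutators of small rank are small rank perturbations of commuting matrices. The question for general matrices was left open there and in \cite{BBG}. Here the limiting ranks need not be integers, and our tiling theorem gives a positive answer for two matrices. We make no claim about three or more.

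\section{Definitions and results}

Let $K$ be an arbitrary field, and let $\F_r$ be the free group on $\gamma_1,\dots,\gamma_r$. We write $\dim$ for dimension over $K$. A \emph{continuous algebra} is a von Neumann regular $K$-algebra $R$ that is complete with respect to a rank function $\rk$ (see Section \ref{cont}). Examples are skew fields and the algebras $\Mat_n(K)$, on which $\rk$ is the usual rank divided by $n$. We identify a representation $\theta$ of $\F_r$ with the tuple $(\theta(\gamma_1),\dots,\theta(\gamma_r))$.

\begin{defin}\label{limit}
A representation $\theta:\F_r\to R^\times$ in a continuous algebra is a limit of the sequence $\{\theta_k:\F_r\to GL(n_k,K)\}_{k=1}^\infty$ if, for every $m$ and every finite $S\subset\F_r$,
$$\rk\theta_k(A)\to\rk\theta(A)$$
uniformly over the $m\times m$ matrices $A$ with entries in the $K$-span of $S$.
\end{defin}

For finite $K$ the uniformity is automatic, and we get the convergence of \cite{E14}. For infinite $K$ it cannot be omitted (Proposition \ref{sharp}). Whenever the ranks converge in this uniform sense, the rank ultraproduct provides a limit.

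If a tuple $X=(X_1,\dots,X_r)$ acts on a vector space and $V$ is a subspace, put $V^+=V+\sum_iX_iV$.

\begin{defin}[\cite{E14}]
The sequence $\{\theta_k\}$ is hyperfinite if for every $\e>0$ there is $d$ such that each $K^{n_k}$ contains subspaces $V_j$ of dimension at most $d$, with the $V_j^+$ independent, $\dim V_j^+<(1+\e)\dim V_j$ and $\sum_j\dim V_j\geq(1-\e)n_k$.
\end{defin}

Let $R$ act on $R^m$ by left multiplication. Given $\theta$, a nonzero finite dimensional $K$-subspace $W$ of some $R^m$ is \emph{$\e$-invariant} if $\dim W^+\leq(1+\e)\dim W$.

\begin{defin}
The representation $\theta:\F_r\to R^\times$ is amenable if for every $\e>0$ and every finite $S\subset R$ there is an $\e$-invariant subspace $W$ such that
\begin{equation}\label{folner}
\dim aW\geq(\rk a-\e)\dim W\qquad\text{for all }a\in S.
\end{equation}
It is uniformly amenable if the same holds with $S=R$.
\end{defin}

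The following is our main theorem.

\begin{theorem}\label{main}
Let $K$ be any field and let $\theta$ be any limit of $\{\theta_k\}_{k=1}^\infty$. The following are equivalent.
\begin{enumerate}
\item The sequence $\{\theta_k\}_{k=1}^\infty$ is hyperfinite.
\item The representation $\theta$ is amenable.
\item The representation $\theta$ is uniformly amenable.
\end{enumerate}
\end{theorem}

In a skew field (\ref{folner}) always holds, and we recover Theorem 3 of \cite{E14} (see the remark in Section \ref{nonamenable}). In general (\ref{folner}) cannot be dropped. The proof never uses invertibility of the generators, so it applies equally to modules over any finitely generated algebra.

To state the finite version, let $X$ be an $r$-tuple of $n\times n$ matrices and put
$$\eta_d(X)=\min\Big(1-\frac1n\sum_j\dim V_j\Big),$$
where the minimum is over families for which the $V_j^+$ are independent and of dimension at most $d$. Note that $\eta_d(X)=0$ if $d\geq n$. Moreover,
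\begin{equation}\label{eta}
\{\theta_k\}\text{ is hyperfinite}\iff\lim_{d\to\infty}\sup_k\eta_d(\theta_k)=0.
\end{equation}
The forward implication is clear. Conversely, a family witnessing $\eta_d\leq\delta$ has $\sum_j(\dim V_j^+-\dim V_j)\leq\delta n$. Its members with $\dim V_j^+\geq(1+\e)\dim V_j$ therefore have total dimension at most $\delta n/\e$, and can be discarded.

A \emph{pencil of size $l$} is an expression $B(X)=B_0+\sum_iB_iX_i$, where the $B_i$ are matrices over $K$ of a common shape, with at most $l$ rows and columns. For tuples $X,Y$ in two continuous algebras let
$$\Delta_l(X,Y)=\sup\{\,|\rk B(X)-\rk B(Y)| : B\text{ is a pencil of size }l\,\}.$$
Thus $\Delta_l(\theta_k,\theta)\to0$ if $\theta$ is a limit of $\{\theta_k\}$. For two tuples of $n\times n$ matrices let
$$\dist(X,Y)=\min_{g\in GL(n,K)}\frac1n\codim\bigcap_i\Ker(gX_i-Y_ig).$$

\begin{theorem}\label{finite}
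For all $r,d\geq1$ and $\e>0$ there is $l$ with the following property. If $X,Y$ are $r$-tuples of square matrices over any field, possibly of different sizes, then
$$\eta_l(Y)\leq\eta_d(X)+2(r+1)\Delta_l(X,Y)+\e.$$
If $X$ and $Y$ have the same size $n\geq l$, then $\dist(X,Y)$ satisfies the same bound.
\end{theorem}

Ranks of pencils determine a tuple up to similarity \cite{DKMV}. The second assertion is a robust form of this for hyperfinite tuples.

Following \cite{E15}, a family of finite dimensional modules over a finite dimensional algebra $\Lambda$ is hyperfinite if, for each $\e>0$, every member $M$ has a submodule of dimension at least $(1-\e)\dim M$ that is a direct sum of modules of dimension bounded in terms of $\e$. Write $\rk_M$ for the normalized rank defined by $M$.

\begin{corol}\label{conj}
Let $K$ be finite and let $M_k,N_k$ be nonzero finite dimensional $\Lambda$-modules, with $\{M_k\}$ hyperfinite. Suppose that $\dim M_k/\dim N_k\to1$ and that $\rk_{M_k}(A)-\rk_{N_k}(A)\to0$ for every matrix $A$ over $\Lambda$. Then $M_k$ and $N_k$ have isomorphic submodules of dimension $(1-o(1))\dim M_k$.
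\end{corol}

Conjecture 1 of \cite{E15} is the case in which the family of all finite dimensional $\Lambda$-modules is hyperfinite. Our last result says that $K[s_1,s_2]$ and $\Z^2$ are stable in the rank metric, uniformly in the field.

\begin{theorem}\label{commute}
For every $\e>0$ there is $\delta>0$ such that the following holds for all $K$ and $n$. If $X_1,X_2\in\Mat_n(K)$ and $\rk(X_1X_2-X_2X_1)\leq\delta$, then there are commuting $Y_1,Y_2\in\Mat_n(K)$ with $\rk(X_i-Y_i)\leq\e$. If the $X_i$ are invertible, the $Y_i$ can be chosen invertible.
\end{theorem}

\section{Continuous algebras}\label{cont}

We collect here the facts about regular rings that we use; see \cite{Goodearl}. A unital ring $R$ is regular if $a\in aRa$ for all $a$. A rank function is a map $\rk:R\to[0,1]$ that vanishes only at $0$, is additive on orthogonal idempotents, and satisfies $\rk1=1$ and $\rk(ab)\leq\min(\rk a,\rk b)$. It defines the metric $\rk(a-b)$.

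Finitely generated submodules of the right module $R^m$ are direct summands. They are closed under finite sums and intersections, and under images and preimages by matrices. The rank function gives each such module $I$ a dimension $|I|$, which is additive on exact sequences, is positive for $I\neq0$, and satisfies $|aR|=\rk a$. The rank of a matrix is the dimension of its image.

Let $\cL$ be the lattice of principal right ideals. Its members are exactly the right annihilators $\Ker a$, $a\in R$, and $|\Ker a|=1-\rk a$. If $R=\Mat_n(F)$ for a field $F$, we identify right ideals with subspaces $I\subset F^n$, so that $|I|=\dim_F(I)/n$.

\begin{lemma}\label{monotone}
Let $R$ be continuous. An increasing sequence $I_n$ in $\cL$ has a least upper bound in $\cL$, and the intersection of a decreasing sequence $I_n$ belongs to $\cL$. In both cases the dimension is $\lim|I_n|$.
\end{lemma}
\begin{proof}
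Choosing complements inductively, write $I_n=e_nR$ with a monotone sequence of commuting idempotents. This sequence is Cauchy. Its limit $e$ is an idempotent of rank $\lim|I_n|$. In the increasing case $ee_n=e_n$, so $eR$ is an upper bound. Its intersection with any other upper bound has the same dimension, so it is the least one. In the decreasing case $e_ne=e$, and $e_nx=x$ for all $n$ implies $ex=x$. Hence $eR=\bigcap I_n$.
\end{proof}

Given fields $K_k$ and a nonprincipal ultrafilter $\omega$, the \emph{rank ultraproduct} is the quotient of $\prod_k\Mat_{n_k}(K_k)$ by the sequences whose rank tends to zero along $\omega$. It is a continuous ring (cf.\ \cite{ES}), and its centre contains the field $\prod_\omega K_k$.

\section{Linear tilings}\label{tilings}

This section contains the tiling theorem on which all our results rest.

A \emph{tile} is a finite dimensional space $P$ with a subspace $P^\circ$ and linear maps $\xi_1,\dots,\xi_r:P^\circ\to P$. Direct sums of tiles are defined componentwise. If a tuple $X$ acts on a space $M$, a \emph{morphism} $P\to X$ is a linear map $h:P\to M$ with $h(\xi_ip)=X_ih(p)$ for $p\in P^\circ$. Morphisms form a vector space $\Hom(P,X)$. For a subspace $U\subset P$ put
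$$U[X]=\sum_{h\in\Hom(P,X)}h(U).$$
For a tuple in a continuous algebra $R$ we take $M=R$, so that $\Hom(P,X)$ and $U[X]$ are right $R$-modules. For matrices we take $M$ to be the column space. The two conventions for $U[X]$ agree under the identification in Section \ref{cont}.

The next lemma is an instance of the observation in \cite{E15} that ranks determine the dimensions of pp-definable subspaces.

\begin{lemma}\label{trace}
Let $U\subset P$ and $\dim P\leq b$. There are pencils $B,B'$ of size $(r+1)b^2$ such that, for every tuple $X$ in a continuous algebra, $U[X]\in\cL$ and
$$|U[X]|=\rk B'(X)-\rk B(X).$$
In particular, $|U[X]|$ and $|U[Y]|$ differ by at most $2\Delta_{(r+1)b^2}(X,Y)$.
\end{lemma}
\begin{proof}
In a basis of $P$ extending one of $P^\circ$, the module $\Hom(P,X)$ is the kernel of a pencil with at most $rb$ rows and $b$ columns. Let $u_1,\dots,u_s$ be a basis of $U$, and let $B$ be the direct sum of $s$ copies of this pencil. Then $U[X]$ is the image of $\Ker B(X)$ under $(h_1,\dots,h_s)\mapsto\sum h_j(u_j)$. This map is given by a row of scalars. Append that row to $B$ to get $B'$. Then $|U[X]|=|\Ker B(X)|-|\Ker B'(X)|$.
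\end{proof}

Let $P_1,\dots,P_c$ be tiles and $Q=\bigoplus_jP_j^{t_j}$. For subspaces $U_j\subset P_j$ we always write $U=\bigoplus U_j\subset\bigoplus P_j$, so that $U[X]=\sum_jU_j[X]$. If $X$ acts on $K^n$ and there is an injective morphism $Q\to X$, then clearly
\begin{equation}\label{hall}
\sum_jt_j\dim U_j\leq\dim U[X].
\end{equation}
We show that this Hall type condition is also nearly sufficient. The first step is a parameter count of a kind familiar from quiver representations; compare Crawley-Boevey \cite{CB} and the embedding criteria of Kerkmann and Reineke \cite{KR}.

\begin{theorem}\label{tiling}
Let $Q=\bigoplus_jP_j^{t_j}$, where $\sum_j\dim P_j\leq b$. Let $Y$ be a tuple acting on $K^n$, and suppose that
\begin{equation}\label{hallk}
\sum_jt_j\dim U_j\leq\dim U[Y]+\kappa\qquad\text{for all subspaces }U_j\subset P_j.
\end{equation}
Put
$$\zeta=1-\frac{\dim Q^\circ}{n}+\frac{(r+1)(\kappa+b^2)}{n}.$$
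Then $\eta_b(Y)\leq\zeta$. Moreover, $\dist(X,Y)\leq\zeta$ for every tuple $X$ on $K^n$ that admits an injective morphism $Q\to X$.
\end{theorem}

For a subspace $S\subset V^m$, let $S^{(i)}\subset V$ consist of the $i$-th coordinates of those vectors in $S$ whose first $i-1$ coordinates vanish. Then $\dim S=\sum_i\dim S^{(i)}$.

\begin{lemma}\label{kernel}
Under the hypotheses of Theorem \ref{tiling}, some morphism $\Phi:Q\to Y$ has $\dim\Ker\Phi\leq\kappa+b^2$.
\end{lemma}
\begin{proof}
Let $\cH=\Hom(Q,Y)=\bigoplus_j\Hom(P_j,Y)^{t_j}$. The \emph{type} of $v\in Q$ is the family $(U_j)$, where $U_j$ is spanned by the $t_j$ components of $v$ in $P_j$. The linear map $\cH\to K^n$, $\Phi\mapsto\Phi v$, has image $U[Y]$.

Suppose that $|K|=q$, and choose $\Phi\in\cH$ uniformly. There are at most $q^{b^2}$ types, and at most $q^{\sum t_j\dim U_j}$ vectors of type $(U_j)$. Each of these lies in $\Ker\Phi$ with probability $q^{-\dim U[Y]}$. By (\ref{hallk}), the expected cardinality of $\Ker\Phi$ is at most $q^{\kappa+b^2}$, as required.

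Now let $K$ be infinite. We first check that (\ref{hallk}) persists over an extension $K'$ of finite degree $m$. A basis of $K'$ identifies $K'\otimes V$ with $V^m$ for every $K$-space $V$. For $K'$-subspaces $U_j\subset K'\otimes P_j$ we have $(U[Y])^{(i)}\supset\sum_jU_j^{(i)}[Y]$. Apply (\ref{hallk}) to the $U_j^{(i)}$, sum over $i$ and divide by $m$. This gives (\ref{hallk}) over $K'$, and hence over the algebraic closure $\overline K$.

Over $\overline K$, consider the variety $Z=\{(\Phi,v):\Phi v=0\}$. The vectors $v$ with prescribed values $u_j=\dim U_j$ form a locally closed set of dimension at most $\sum t_ju_j+b^2$. The fibre of $Z$ over such a vector has dimension at most $\dim\cH-\sum t_ju_j+\kappa$. Hence $\dim Z\leq\dim\cH+\kappa+b^2$, and some fibre of $Z\to\cH$ has dimension at most $\kappa+b^2$. The morphisms with such a kernel form a nonempty Zariski open subset of an affine space. Since $K$ is infinite, this subset has a $K$-point.
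\end{proof}

\begin{proof}[Proof of Theorem \ref{tiling}]
Take $\Phi$ from Lemma \ref{kernel}, and list the summands of $Q$ as $Q_\nu$. From a union of bases of the $Q_\nu$ select a basis modulo $\Ker\Phi$. This gives subspaces $C_\nu\subset Q_\nu$ such that $\bigoplus C_\nu$ is a complement of $\Ker\Phi$. Put
$$V_\nu=\{p\in Q_\nu^\circ:\ p,\xi_1p,\dots,\xi_rp\in C_\nu\}.$$
Then $\sum\dim V_\nu\geq\dim Q^\circ-(r+1)\dim\Ker\Phi\geq(1-\zeta)n$. The spaces $(\Phi V_\nu)^+\subset\Phi C_\nu$ are independent and have dimension at most $b$. Thus $\eta_b(Y)\leq\zeta$.

If $\Psi:Q\to X$ is injective, choose $g\in GL(n,K)$ with $g\Psi=\Phi$ on $\bigoplus C_\nu$. Then $gX_i=Y_ig$ on $\Psi(\bigoplus V_\nu)$.
\end{proof}

\section{Boundedly many tiles suffice}

The error in Theorem \ref{tiling} depends on the number of different tiles. Over an infinite field, the pieces of a hyperfinite decomposition may be pairwise non-isomorphic. We regroup them by polynomial interpolation, and then prove Theorem \ref{finite}.

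\begin{propo}\label{few}
For all $r,d$ and $\e>0$ there is $b$, independent of $K$, with the following property. Every $r$-tuple $X$ on $K^n$ admits an injective morphism from some $Q=\bigoplus P_j^{t_j}$ with
$$\sum_j\dim P_j\leq b,\qquad\dim Q^\circ\geq(1-\eta_d(X)-\e)n.$$
\end{propo}

Let $\Pi_N$ be the space of polynomials of degree at most $N$ in $s$ commuting variables. We need a weak form of Macaulay's bound on Hilbert functions.

\begin{lemma}\label{hilbert}
Let $J$ be an ideal of the polynomial ring, let $E=\Pi_N/(J\cap\Pi_N)$, and let $E^\circ$ be the image of $\Pi_{N-1}$ in $E$. Then $\dim E^\circ\geq(1-s^2/N)\dim E$.
\end{lemma}
\begin{proof}
We may assume $s\geq1$. Fix a monomial order refining the degree. The monomials that are not leading monomials of elements of $J$ are closed under division. Those of degree at most $N$ form a basis of $E$, and exactly $m=\dim E-\dim E^\circ$ of them have degree $N$. Some variable occurs with exponent at least $N/s$ in at least $m/s$ of these $m$ monomials. Dividing them by powers of that variable gives at least $mN/s^2$ distinct basis elements.
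\end{proof}

\begin{proof}[Proof of Proposition \ref{few}]
Let the nonzero spaces $V_\nu$ attain $\eta_d(X)$. We treat separately each of the at most $d^2$ values of $(a,e)=(\dim V_\nu,\dim V_\nu^+)$. Let $S_1$ be the set of indices with a given value. Identify $V_\nu\subset V_\nu^+$ with $K^a\subset K^e$. The maps $X_i:V_\nu\to V_\nu^+$ become $e\times a$ matrices, whose entries form a point $z_\nu\in K^s$, where $s=rae$. Fix $N\geq r^2d^4/\e$.

Given a nonempty $S_m$, choose $B_m\subset S_m$ so that the evaluations at $z_\nu$, $\nu\in B_m$, form a basis of the span in $\Pi_N^*$ of the evaluations indexed by $S_m$. Put $S_{m+1}=S_m\setminus B_m$. The sets $B_m$ are nonempty and partition $S_1$. Let $J_m$ be the ideal of polynomials vanishing at all $z_\nu$ with $\nu\in S_m$, and define $E_m^\circ\subset E_m$ as in Lemma \ref{hilbert}. Evaluation is an isomorphism $E_m\to K^{B_m}$.

Make $T_m=K^e\otimes E_m$ a tile with $T_m^\circ=K^a\otimes E_m^\circ$, letting $\xi_i$ be multiplication by the $i$-th $e\times a$ matrix of variables. Evaluation is a morphism $T_m\to X$ that maps $T_m$ bijectively onto $\bigoplus_{\nu\in B_m}V_\nu^+$. By Lemma \ref{hilbert}, $\dim T_m^\circ\geq(1-\e)\dim T_m$.

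The tile $T_m$ depends only on $J_m\cap\Pi_N$. These proper subspaces of $\Pi_N$ increase with $m$. Hence at most $\dim\Pi_N$ different tiles occur, each of dimension at most $d\dim\Pi_N$. The sum of all the $T_m$, over all $(a,e)$, is the required $Q$, with $b=d^3(N+1)^{2rd^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Apply Proposition \ref{few} to $X$ with $\e/2$, and choose
$$l\geq\max\{(r+1)b^2,\ 2(r+2)b^2/\e\}.$$
Let $n,n'$ be the sizes of $X,Y$. We may assume $n'\geq l$, since otherwise $\eta_l(Y)=0$. Put $t_j'=\lfloor t_jn'/n\rfloor$ and $Q'=\bigoplus P_j^{t_j'}$. By (\ref{hall}) and Lemma \ref{trace},
$$\sum_jt_j'\dim U_j\leq n'|U[X]|\leq\dim U[Y]+2\Delta_l(X,Y)\,n'.$$
Also $\dim (Q')^\circ\geq(1-\eta_d(X)-\e/2)n'-b$. Theorem \ref{tiling} now gives the bound for $\eta_l(Y)\leq\eta_b(Y)$. If $n=n'$, then $Q'=Q$, and it gives the bound for $\dist(X,Y)$ as well.
\end{proof}

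\begin{proof}[Proof of Corollary \ref{conj}]
Passing to subsequences, we may assume that the dimensions are bounded or tend to infinity. In the first case we may take $M_k=M$ and $N_k=N$ constant, as $K$ is finite. These modules have the same dimension and the same ranks. A presentation matrix of any finite dimensional module $Z$ then shows that $\dim\Hom_\Lambda(Z,M)=\dim\Hom_\Lambda(Z,N)$. By Auslander's theorem \cite{Auslander}, these equalities imply $M\cong N$.

In the second case, let a basis of $\Lambda$ act on $M_k$ and $N_k$, and pad the smaller tuple with zeros to a common size $n_k$. There are finitely many pencils of size $l$, so $\Delta_l\to0$ for each $l$. By Theorem \ref{finite}, the distance of the tuples tends to zero. Hence for suitable $g_k\in GL(n_k,K)$ the space
$$\{v\in M_k:\ g_kv\in N_k,\ \ g_k(av)=a\,g_kv\text{ for all }a\in\Lambda\}$$
has codimension $o(n_k)$. It is a submodule of $M_k$, and $g_k$ embeds it in $N_k$.
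\end{proof}

\section{Amenability is uniform}

Our aim in this section is to pass from finite sets $S$ in (\ref{folner}) to $S=R$. This is needed because the ideals that occur in the Hall condition for a tile depend on the tile itself.

\begin{propo}\label{uniform}
An amenable representation in a continuous algebra is uniformly amenable.
\end{propo}

The argument plays the role of Day's convexity trick \cite{Day}. Since $\cL$ has no linear structure, we use Ekeland's principle \cite{Ekeland} in place of the Hahn--Banach theorem: if $E$ is continuous and bounded below on a complete metric space and $c>0$, then there is a point $f$ with $E(g)\geq E(f)-c\,d(f,g)$ for all $g$.

Call $f:\cL\to[0,1]$ \emph{admissible} if it is increasing, continuous along decreasing sequences, and satisfies
$$f(I+J)+f(I\cap J)\geq f(I)+f(J).$$
Convex combinations and uniform limits of admissible functions are admissible. For a nonzero finite dimensional $W\subset R^m$, the function
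$$f_W(I)=\dim(W\cap I^{\oplus m})/\dim W$$
is admissible. Inequality (\ref{folner}) says that $f_W(I)\leq|I|+\e$ for $I=\Ker a$.

For admissible $f$ and $\lambda>0$ put
$$G(f,\lambda)=\sup_{I\in\cL}\,(f(I)-\lambda|I|).$$
This is $1$-Lipschitz in $f$ for the supremum norm, and in $\lambda$. The \emph{$(f,\lambda)$-defect} of $I$ is $G(f,\lambda)-f(I)+\lambda|I|$. An ideal of defect zero is \emph{$(f,\lambda)$-optimal}.

\begin{lemma}\label{optimal}
\begin{enumerate}
\item[(a)] If $J_1,J_2,\dots$ have summable $(f,\lambda)$-defects, then there is an $(f,\lambda)$-optimal $J$ with $\limsup g(J_n)\leq g(J)$ for all admissible $g$. In particular, optimal ideals exist.
\item[(b)] Let $\lambda<\mu$. If $I$ has $(f,\lambda)$-defect $\delta$ and $J$ is $(f,\mu)$-optimal, then $|J|-|I\cap J|\leq\delta/(\mu-\lambda)$. In particular, $J\subset I$ when $\delta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
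(a) Let $\delta_n$ be the defect of $J_n$. The defect of a sum of two ideals is at most the sum of their defects. By Lemma \ref{monotone} and the monotonicity of $f$, the least upper bound $J_m'$ of $J_m,J_{m+1},\dots$ has defect at most $\sum_{n\geq m}\delta_n$. The $J_m'$ decrease, so $J=\bigcap J_m'$ has defect zero. Finally, $g(J_m)\leq g(J_m')\to g(J)$.

(b) Add the inequalities
$$f(I+J)-\lambda|I+J|\leq f(I)-\lambda|I|+\delta,\qquad f(I\cap J)-\mu|I\cap J|\leq f(J)-\mu|J|,$$
and use admissibility and $|I+J|-|I|=|J|-|I\cap J|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
Fix $\e>0$. Let $\cC$ be the closed convex hull, in the supremum norm, of the functions $f_W$ with $W$ $\e$-invariant. A rational convex combination of such functions is again of this form, as one sees by taking a direct sum with suitable multiplicities. So these functions are dense in $\cC$, and it suffices to find $f\in\cC$ with $G(f,1)<\e$.

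Fix an integer $N>5/\e$. Put $\lambda_t=1+t/N^2$ for $0\leq t\leq N+1$, and
$$E(f)=\frac1N\sum_{t=1}^NG(f,\lambda_t).$$
Let $f\in\cC$ be given by Ekeland's principle with $c=1/N$. Choose $(f,\lambda_t)$-optimal ideals $I_t$. By amenability there is $g\in\cC$ with $g(I_t)\leq|I_t|+1/N$ for all $t$. Put $f_n=(1-2^{-n})f+2^{-n}g$. By the choice of $f$,
\begin{equation}\label{ek}
2^n\big(E(f_n)-E(f)\big)\geq-1/N.
\end{equation}

Fix $1\leq t\leq N$, and choose $J_n$ of $(f_n,\lambda_t)$-defect at most $4^{-n}$. Its $(f,\lambda_t)$-defect is at most $3\cdot2^{-n}$. The ideal $J$ supplied by Lemma \ref{optimal}(a) lies in $I_{t-1}$ by (b). Applying (b) also to $J_n$ and $I_{t+1}$, we get
$$\limsup g(J_n)\leq|I_{t-1}|+1/N,\qquad\liminf|J_n|\geq|I_{t+1}|.$$
Since $\lambda_t\geq1$,
$$G(f_n,\lambda_t)\leq(1-2^{-n})G(f,\lambda_t)+2^{-n}\big(g(J_n)-|J_n|\big)+4^{-n}.$$
Therefore
$$\limsup_n\,2^n\big(G(f_n,\lambda_t)-G(f,\lambda_t)\big)\leq|I_{t-1}|-|I_{t+1}|+\frac1N-G(f,\lambda_t).$$
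Average over $t$. The dimensions telescope, and (\ref{ek}) yields $-1/N\leq3/N-E(f)$. Hence $G(f,1)\leq E(f)+1/N\leq5/N<\e$.
\end{proof}

\section{Amenable limits}

We can now prove one direction of Theorem \ref{main}.

\begin{propo}\label{forward}
A sequence $\{\theta_k\}$ with an amenable limit $\theta$ is hyperfinite.
\end{propo}
\begin{proof}
Fix $\e>0$. By Proposition \ref{uniform} there is an $\e$-invariant $W\subset R^m$ with $f_W(I)\leq|I|+\e$ for all $I\in\cL$. Consider the tile $P=W^+$ with $P^\circ=W$ and $\xi_i=\theta(\gamma_i)$. Put $w=\dim W$ and $b=\dim P$.

The coordinate projections are morphisms $P\to\theta$, so every subspace $U\subset P$ lies in $U[\theta]^{\oplus m}$. Hence
$$\dim U\leq\dim(U\cap W)+\e w\leq(|U[\theta]|+2\e)w.$$
For large $k$, Lemma \ref{trace} gives $|U[\theta]|\leq|U[\theta_k]|+\e$ for all $U$ simultaneously. Thus $Q=P^{\lfloor n_k/w\rfloor}$ and $\theta_k$ satisfy (\ref{hallk}) with $\kappa=3\e n_k$. By Theorem \ref{tiling},
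$$\eta_b(\theta_k)\leq3(r+1)\e+\frac{w+(r+1)b^2}{n_k}.$$
So the indices $k$ with $\eta_b(\theta_k)>(3r+4)\e$ have bounded $n_k$. If $d\geq b$ exceeds this bound, then $\eta_d(\theta_k)\leq(3r+4)\e$ for every $k$. Now apply (\ref{eta}).
\end{proof}

\section{Non-amenable limits}\label{nonamenable}

It remains to rule out non-amenable limits of hyperfinite sequences. After that we show that the hypotheses of Theorem \ref{main} are needed.

\begin{propo}\label{backward}
Every limit $\theta$ of a hyperfinite sequence $\{\theta_k\}$ is uniformly amenable.
\end{propo}
\begin{proof}
Let $0<\delta<1/4$. Choose $d$ with $\eta_d(\theta_k)\leq\delta$ for all $k$, and let $b$ be given by Proposition \ref{few} for $r,d,\delta$. Fix $k$ with $\Delta_{(r+1)b^2}(\theta_k,\theta)\leq\delta$, and write $n=n_k$. There is an injective morphism $Q=\bigoplus P_j^{t_j}\to\theta_k$ with $\sum\dim P_j\leq b$ and $\dim Q^\circ\geq(1-2\delta)n$.

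The right $R$-module $\Hom(P_j,\theta)$ is finitely generated. Let $g_j:P_j\to R^{m_j}$ be the map whose coordinates are a set of generators. Put $g=\bigoplus g_j^{\oplus t_j}:Q\to R^m$ and $W=g(Q^\circ)$.

Let $a\in R$ and $U_j=\Ker(ag_j)$. Then $a$ annihilates the image of $U_j$ under every morphism $P_j\to\theta$, so $|U[\theta]|\leq1-\rk a$. By (\ref{hall}) and Lemma \ref{trace},
$$\dim\Ker(ag)=\sum_jt_j\dim U_j\leq n|U[\theta_k]|\leq(1-\rk a+2\delta)n.$$
It follows that $\dim aW\geq(\rk a-4\delta)n$ for every $a\in R$. In particular, $\dim W\geq(1-4\delta)n$. On the other hand $W^+\subset g(Q)$, so $\dim W\leq\dim W^+\leq n$. Thus $W$ is $\e$-invariant and satisfies (\ref{folner}) with $S=R$, for $\e=4\delta/(1-4\delta)$.
\end{proof}

Uniform amenability implies amenability, so Propositions \ref{forward} and \ref{backward} prove Theorem \ref{main}. \qed

\vskip 0.15in
\noindent{\bf Remark.}
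Let $R=D$ be a skew field generated over $K$ by the image of $\theta$. Then $\theta$ is amenable if and only if $\e$-invariant subspaces $W\subset D^m$ exist for all $\e$. Since $(W^{(i)})^+\subset(W^+)^{(i)}$, we may then take $m=1$. For $1/j$-invariant subspaces $W_j\subset D$, the elements $a$ with $\dim(W_j+aW_j)/\dim W_j\to1$ form a division subalgebra, as noted in \cite{E14}, and hence all of $D$. So $\theta$ is amenable exactly when every finite subset of $D$ has almost invariant finite dimensional subspaces in $D$. This is the amenability of $D$ used in \cite{E14}.

\vskip 0.15in
The next examples combine Kronecker modules built from dimension expanders (cf.\ \cite{E15,Eckert}) with varying scalars. Bachner \cite{Bachner} used varying scalars to show that his conjugacy theorem needs uniformity.

\begin{propo}\label{sharp}
There is $r$ for which the following hold.
\begin{enumerate}
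\item[(a)] Over every finite field, some non-hyperfinite sequence has a limit with a nonzero finite dimensional subspace $W=W^+$.
\item[(b)] Over every infinite field, some non-hyperfinite sequence satisfies $\rk\theta_k(A)\to\rk\theta(A)$ for each matrix $A$ over $K\F_r$, where $\theta(\gamma_i)=s_i$ in the commutative, hence amenable, field $K(s_1,\dots,s_r)$.
\end{enumerate}
\end{propo}
\begin{proof}
By Bourgain and Yehudayoff \cite{BY}, there are $r$ and $\alpha>0$ such that, over any field and for arbitrarily large $n$, some maps $T_1=1,T_2,\dots,T_r$ on $K^n$ satisfy $\dim\sum_iT_iS\geq(1+\alpha)\dim S$ whenever $\dim S\leq n/2$. For $\lambda\in(K^\times)^r$ define commuting invertible maps on $K^n\oplus K^n$ by
$$X_i(v,w)=\lambda_i(v,w)+(0,T_iv).$$
Let $d\leq n/2$, let the $V_j$ attain $\eta=\eta_d(X)$, and let $S_j$ be the projection of $V_j$ to the first summand. Then $\sum\dim S_j\geq(1-2\eta)n$. The subspaces $0\oplus\sum_iT_iS_j\subset V_j^+$ are independent, so $(1+\alpha)(1-2\eta)\leq1$. Hence no sequence $\theta_k$ of such tuples with $n\to\infty$ is hyperfinite.

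For (a), take all $\lambda_i=1$ and pass to a convergent subsequence. In a limit, $(\theta(\gamma_i)-1)(\theta(\gamma_j)-1)=0$, so we can take $W=\theta(K\F_r)$.

For (b), enumerate the nonzero polynomials over a countably infinite subfield $K_0$. For $\theta_k$ use a point $\lambda^k\in(K_0^\times)^r$ at which the first $k$ of them do not vanish. Expanding coefficients in a $K_0$-basis of $K$, we see that each nonzero polynomial $p$ over $K$ has $p(\lambda^k)\neq0$ for large $k$. Then $p(\theta_k)$ is invertible, being a nonzero scalar plus a nilpotent. Given $A$, the matrix $\theta(A)$ is equivalent to a diagonal matrix of zeros and ones over $K[s_1^{\pm1},\dots,s_r^{\pm1},1/p]$ for some $p\neq0$. So $\rk\theta_k(A)=\rk\theta(A)$ for large $k$.
\end{proof}

\section{Almost commuting matrices}

This last section is devoted to Theorem \ref{commute}. Suppose that one of its two assertions fails for some $\e$. We get counterexamples $X^k=(X_1^k,X_2^k)$ of size $n_k$ over fields $K_k$, whose commutators have normalized rank tending to zero. The commutators are nonzero, so $n_k\to\infty$.

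All limits in $k$ are now taken along a nonprincipal ultrafilter $\omega$. Let $L=\prod_\omega K_k$, and let $x=(x_1,x_2)$ be the resulting commuting pair in the rank ultraproduct $R$. The polynomial ring $L[s_1,s_2]$ acts on $R$ from the left through $s_i\mapsto x_i$. By the \emph{invertible case} we mean that $x_1,x_2$ are invertible. We obtain a contradiction by showing that the distance from $X^k$ to the commuting pairs tends to zero, and likewise for commuting invertible pairs in the invertible case.

\begin{lemma}\label{split}
Let $I\in\cL$ be invariant under $x_1,x_2$, let $\Sigma\subset L[s_1,s_2]$ be a multiplicative set, and let $\delta>0$. There are independent invariant $I',I''\in\cL$ inside $I$, with $|I'|+|I''|\geq|I|-\delta$, such that every element of $\Sigma$ is injective on $I'$ and some element of $\Sigma$ annihilates $I''$.
\end{lemma}
\begin{proof}
Choose $f_1\mid f_2\mid\cdots$ in $\Sigma$ with $|f_jI|\to\beta=\inf_{f\in\Sigma}|fI|$. By Lemma \ref{monotone}, $I'=\bigcap f_jI$ has dimension $\beta$. For $g\in\Sigma$ we have $|I'\cap\Ker g|\leq|f_jI|-|gf_jI|\to0$. Take $I''=I\cap\Ker f_j$ with $j$ large.
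\end{proof}

Apply the lemma to $I=R$ and the nonzero elements of $L[s_1,s_2]$. Apply it to the resulting $I''$ and the nonzero elements of $L[s_1]$, and then once more with $L[s_2]$. We get four independent invariant ideals of total dimension at least $1-3\delta$. An injective endomorphism of a member of $\cL$ is bijective, by dimension. So, up to exchanging the variables, each of the four ideals is of one of the following types.
\begin{itemize}
\item[(A)] Every nonzero polynomial acts invertibly.
\item[(B)] Every nonzero element of $L[s_1]$ acts invertibly, and some nonzero $f\in L[s_1,s_2]$ acts as zero.
\item[(C)] Some nonzero $g_1(s_1)$ and $g_2(s_2)$ act as zero.
\end{itemize}
Write the four ideals as $e_jR$ with orthogonal idempotents $e_j$, and put $e_0=1-\sum_{j=1}^4e_j$. Since $x_ie_j=e_jx_ie_j$ for $j\geq1$, the element $x_i$ is within $3\delta$ of $e_0+\sum_{j=1}^4e_jx_ie_j$. Orthogonal idempotents lift modulo ideals of regular rings \cite{Goodearl}, so the $e_j$ are represented by orthogonal idempotent matrices. As $\delta$ is arbitrary, it suffices to treat the compressions of $X^k$ to each nonzero corner $e_jRe_j$. The invertible case passes to these corners. Thus we may assume that $R$ itself is of type (A), (B) or (C).

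Type (C) is the stability of finite dimensional algebras \cite{BBG}, and we use the short argument from \cite{E15}. We may take $g_1,g_2$ monic of degree at least two, with nonzero constant terms in the invertible case. Represent them by such polynomials $g_{1,k},g_{2,k}$ over $K_k$, of the same degrees. Let $\Lambda_k=K_k[s_1,s_2]/(g_{1,k},g_{2,k})$, and define a linear map $\phi_k$ on its monomial basis by $\phi_k(s_1^is_2^j)=(X_1^k)^i(X_2^k)^j$. Since $\dim\Lambda_k$ is bounded, the space
$$H_k=\{v:\ \phi_k(ab)v=\phi_k(a)\phi_k(b)v\text{ for all }a,b\in\Lambda_k\}$$
has codimension $o(n_k)$. For $v\in H_k$, both $\phi_k(ab)\phi_k(c)v$ and $\phi_k(a)\phi_k(b)\phi_k(c)v$ equal $\phi_k(abc)v$. So $H_k$ is invariant and is a $\Lambda_k$-module. Keep $X_i^k$ on $H_k$ and use the identity on a complement. This settles type (C).

For the other two types we first compute the ranks; compare \cite{JL}. Let $F=L(s_1,s_2)$.

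\begin{lemma}\label{mixture}
In types (A) and (B) there are finitely many commuting pairs $A^j$ in $\Mat_{m_j}(F)$, with entries in $L(s_1)[s_2]$, and weights $\alpha_j>0$ of sum one, such that
$$\rk B(x)=\sum_j\alpha_j\rk B(A^j)$$
for every pencil $B$ over $L$. In the invertible case the pairs $A^j$ are invertible.
\end{lemma}
\begin{proof}
In type (A) the field $F$ embeds in $R$, and we take the single pair $(s_1,s_2)$.

In type (B) the principal ideal domain $L(s_1)[s_2]$ maps to $R$. For a monic irreducible $p$ in this ring, put $c_i=|\Ker p^i|$. The increments of this sequence are nonincreasing, since $p$ embeds $\Ker p^{i+1}/\Ker p^i$ in $\Ker p^i/\Ker p^{i-1}$. Moreover, $c_i=c_{i-1}$ unless $p^i\mid f$. So the numbers
$$\alpha_{p,i}=i(2c_i-c_{i-1}-c_{i+1}),\qquad i\geq1,$$
are nonnegative, vanish unless $p^i\mid f$, and satisfy $c_m=\sum_i\alpha_{p,i}\min(m,i)/i$.

Let $A^{p,i}$ consist of the scalar $s_1$ and the companion matrix of $p^i$. The normalized nullity of $p^m(A^{p,i})$ is $\min(m,i)/i$, and polynomials prime to $p$ are invertible at $A^{p,i}$. Nullity is additive over coprime factors. Hence
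$$|\Ker q(x)|=\sum_{p,i}\alpha_{p,i}\,|\Ker q(A^{p,i})|$$
for all nonzero $q\in L(s_1)[s_2]$. Taking $q=f$ shows that the weights sum to one. The Smith normal form extends the formula to matrices. In the invertible case $p=s_2$ has weight zero, so the companion matrices that occur are invertible.
\end{proof}

We now construct tiles over $L$ that extend to commuting pairs. Choose a nonzero $v\in L[s_1]$, divisible by $s_1$, such that all $vA_i^j$ have polynomial entries. In the invertible case, require also that the $A_i^j$ be invertible over $\mathcal O=L[s_1,s_2^{\pm1},1/v]$. Put $u=1+v^m$, where $m$ will be large, and
$$C=L[s_1,s_2]/(u(s_1),u(s_2)).$$
Both $v(s_1)$ and $s_2$ are invertible in $C$, so $\mathcal O$ maps to $C$. Thus $A^j$ induces a commuting pair $\bar A^j$ on $C^{m_j}$, which is invertible in the invertible case.

Let $\Pi$ be the space of polynomials of degree less than $\deg u$ in each variable. It maps bijectively onto $C$. Define tiles by
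$$P_j=\Pi^{m_j}\subset F^{m_j},\qquad P_j^\circ=\{p\in P_j:\ A_1^jp,\,A_2^jp\in P_j\},\qquad\xi_i=A_i^j.$$
The natural map $P_j\to C^{m_j}$ is a bijective morphism to $\bar A^j$. The space $P_j^\circ$ contains $vp$ for every polynomial vector $p$ with degrees less than $\deg u-c$, where $c$ does not depend on $m$. Given $\delta>0$, we can therefore fix $m$ with $\dim_LP_j^\circ\geq(1-\delta)\dim_LP_j$ for all $j$.

Let $U_j\subset P_j$ be $L$-subspaces. The space $U[A^j]$ contains the $F$-span of $U_j$. If this span has $F$-dimension $e$, it projects injectively to some $e$ coordinates, so $\dim_LU_j\leq e\dim_L\Pi$. By Lemmas \ref{trace} and \ref{mixture},
\begin{equation}\label{hallL}
|U[x]|=\sum_j\alpha_j|U[A^j]|\geq\sum_j\alpha_j\frac{\dim_LU_j}{\dim_LP_j}.
\end{equation}

The tiles $P_j$ and the pairs $\bar A^j$ are described by finitely many elements of $L$. Choose representing sequences for them. For $\omega$-almost all $k$ we obtain tiles $P_{j,k}$ over $K_k$ of the same dimensions, with bijective morphisms to commuting pairs $\bar A^{j,k}$. These pairs are invertible in the invertible case. Put
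$$t_{j,k}=\lfloor\alpha_jn_k/\dim_LP_j\rfloor,\qquad Q_k=\bigoplus_jP_{j,k}^{t_{j,k}}.$$
Let $\kappa_k\geq0$ be the least constant for which $Q_k$ and $X^k$ satisfy (\ref{hallk}), and choose subspaces $U_{j,k}$ attaining it. Their ultraproducts are $L$-subspaces $U_j\subset P_j$. The pencils constructed in Lemma \ref{trace} for the $U_{j,k}$ represent the pencils for the $U_j$. Hence, by (\ref{hallL}),
$$\lim_\omega\frac{\kappa_k}{n_k}=\sum_j\alpha_j\frac{\dim_LU_j}{\dim_LP_j}-|U[x]|\leq0.$$

Finally, let $Y^k$ be the direct sum of $t_{j,k}$ copies of each $\bar A^{j,k}$, padded with identity matrices to size $n_k$. This is a commuting pair, invertible in the invertible case, and it admits an injective morphism from $Q_k$. Theorem \ref{tiling} gives $\lim_\omega\dist(Y^k,X^k)\leq\delta$. Since $\delta$ was arbitrary, Theorem \ref{commute} follows. \qed

\end{document}
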